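\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage[vmargin=3cm,hmargin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}

\title{Flags of lattices and algebraic cycles on abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Engel, de Gaay Fortman and Schreieder showed that the integral Hodge conjecture fails for a very general principally polarized abelian variety $(X,\Theta)$ of dimension at least four. This leaves the question of which multiples of the minimal class $[\Theta]^k/k!$ are algebraic. We answer it for all $k\le\frac12\dim X$: the class of every subvariety of codimension $k$ is an integer multiple of $[\Theta]^k$. The proof rests on a statement about sums of determinants attached to flags of lattices.
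\end{abstract}

\maketitle

\section{Introduction}

Fix integers $g\ge k\ge1$ and put $N=\Z^g$. For a direct summand $W\subseteq N$, write $W^*=\operatorname{Hom}(W,\Z)$. A \emph{labelled flag} consists of summands $W_0\subsetneq\dots\subsetneq W_r$ of $N$, linear forms $u_1,\dots,u_q\in W_r^*$, and a polyvector $\xi\in\Lambda^kW_0$. Labelled flags generate the groups
\[
K_{r,q}=\bigoplus_{W_0\subsetneq\dots\subsetneq W_r}\ \bigoplus_{u_1,\dots,u_q\in W_r^*}\Lambda^kW_0\qquad(r,q\ge0),
\]
which carry two commuting differentials:
\begin{enumerate}
\item[(i)] the alternating sum of the maps deleting one $W_i$, where $\xi$ is viewed in $\Lambda^kW_1$ if $W_0$ is deleted, and the forms are restricted to $W_{r-1}$ if $W_r$ is deleted;
\item[(ii)] the bar differential, which sends $[u_1|\dots|u_q]$ to
\[
[u_2|\dots|u_q]+\sum_{i=1}^{q-1}(-1)^i[u_1|\dots|u_i+u_{i+1}|\dots|u_q]+(-1)^q[u_1|\dots|u_{q-1}].
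\]
\end{enumerate}
Let $K$ be the total complex. The \emph{determinant} of a labelled flag is $\langle u_1\wedge\dots\wedge u_k,\xi\rangle$ if $(r,q)=(0,k)$, and zero otherwise. By multilinearity it vanishes on boundaries, so it defines a homomorphism $\det\colon H_k(K)\to\Z$. In large rank this is a complete invariant.

\begin{theorem}\label{Flags}
If $g\ge2k$, then $\det\colon H_k(K)\to\Z$ is an isomorphism.
\end{theorem}

The simplest cycle in $K$ is the unit cube cut into $k!$ simplices. Let $\mathbf e_1,\dots,\mathbf e_g$ be the standard basis of $N$, let $W_0$ be spanned by the first $k$ vectors, and set
\[
\beta=\sum_{\nu\in S_k}\operatorname{sgn}(\nu)\,[\mathbf e^*_{\nu(1)}|\dots|\mathbf e^*_{\nu(k)}]\otimes\mathbf e_1\wedge\dots\wedge\mathbf e_k .
\]
Since $\det\beta=k!$, Theorem \ref{Flags} shows that the class of $\beta$ is divisible by $k!$ when $g\ge2k$.

Theorem \ref{Flags} has a parallel in Rudenko's approach (\cite{Rud14}, continued in \cite{Kra26}) to dissections into simplices of equal volume, a subject that goes back to \cite{Mon70} and \cite{Mea79}. Rudenko replaces a dissection by a graph labelled with vectors and attaches a lattice to each vertex. He then uses the inclusions among these lattices, localized at $2$, to control the parity of a sum of determinants. For $g=k=2$, a trivalent graph with a $\Z^2$-valued flow gives a cycle in $K$. There $H_2(K)$ is generated by $\beta$, so the sum of the determinants is even, which is the base case of his argument. We study such sums in higher rank and at all primes, and apply the result to algebraic cycles.

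Let $(X,\Theta)$ be a very general principally polarized complex abelian variety of dimension $g$. Its integral Hodge classes of degree $2k$ are the multiples of $\theta_k=[\Theta]^k/k!$ (\cite{Mat58}). Let $m_k(g)$ be the least positive integer $m$ such that $m\theta_k$ is the class of an algebraic cycle. It divides $k!$, and the problem is to find it. Engel, de Gaay Fortman and Schreieder (\cite{EGFS25a}) disproved the integral Hodge conjecture for abelian varieties by showing that $m_k(g)$ is even for $g\ge4$ and $2\le k<g$. They deduced that these numbers equal $2$ for $g=4,5$, and later found that $m_5(6)=6$ (\cite{EGFS25b}). Engel and Schreieder (\cite{ES26}) proved that, for $k<g$, every prime $p\le(k+1)/2$ divides $m_k(g)$. We determine $m_k(g)$ in all codimensions up to the middle one.

\begin{theorem}[Algebraic classes up to the middle codimension]\label{Cycles}
Let $(X,\Theta)$ be a very general principally polarized complex abelian variety of dimension $g$. If $2k\le g$, then the class of every subvariety of codimension $k$ is an integer multiple of $[\Theta]^k$; that is, $m_k(g)=k!$. If $2k>g$, then $(g-k)!$ divides $m_k(g)$.
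\end{theorem}

Thus for $2k\le g$ the integral Hodge classes of degree $2k$ modulo the algebraic ones form a cyclic group of order $k!$. Equivalently, every subvariety of dimension at least $g/2$ has $\Theta$-degree divisible by $g!$. The hypothesis cannot be relaxed to $2k\le g+1$, since $m_2(3)=1$ and $m_3(5)=2$. We do not determine $m_k(g)$ for $2k>g$.

To pass from Theorem \ref{Flags} to Theorem \ref{Cycles}, we take the finitely many lattices that witness the divisibility of $\beta$ and realize them as the lattices of vanishing cycles of a degeneration with several parameters. Intersection numbers with a subvariety of class $m\theta_k$ then give an integer-valued homomorphism that sends $\beta$ to $\pm m$. The use of such degenerations is due to \cite{EGFS25a}. One version of that paper expresses the obstruction for curves as the non-formality of a diagram attached to the degeneration, and our homomorphism is a codimension $k$ analogue. The proof of Theorem \ref{Flags} draws on Lusztig's computations with Tits buildings (\cite{Lus74}) and on Scorichenko's comparison of split injections with arbitrary linear maps (\cite{Sco00}). The use of Artin vanishing in Lemma \ref{Section} was suggested by \cite{Bha20}.

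\section{Proof of Theorem \ref{Flags}}

Call a chain map \emph{$j$-connected} if its cone has no homology in degrees $\le j$. Such a map is an isomorphism on $H_i$ for $i<j$, and a composite of $j$-connected maps is $j$-connected. If a map of first quadrant double complexes is $(j-i)$-connected on the $i$-th row for every $i$, then it is $j$-connected on total complexes.

Fix a prime $p$ and put $A=\Z_{(p)}$. In this section a \emph{lattice} is a free $A$-module $L$ of finite rank, $L^*$ is its $A$-dual, and $\overline L=L/pL$.

\begin{lemma}\label{Hyperplanes}
Let $\Pi$ be a lattice of rank $h$, and let $(\ell_a)$ be an ordered family of linear forms generating $\Pi^*$. For a finite set of indices $I$ put $H_I=\bigcap_{a\in I}\ker\ell_a$. Then the complex
\[
\dots\longrightarrow\bigoplus_{|I|=2}\Lambda^kH_I\longrightarrow\bigoplus_{|I|=1}\Lambda^kH_I\longrightarrow\Lambda^k\Pi,
\]
graded by $|I|$, has no homology in degrees less than $h-k$.
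\end{lemma}

\begin{proof}
Passing to a direct limit, we may assume that the family is finite, and we use induction on its size. There is nothing to prove if $h\le k$.

Suppose that $h>k$ and the forms are a basis. The monomials in the dual basis split the complex into a direct sum. Each summand is the augmented chain complex of a simplex with $h-k$ vertices, which is acyclic.

If the forms are not a basis, then by Nakayama's lemma some form $\ell$ can be removed so that the others still generate $\Pi^*$. Their restrictions generate $(\ker\ell)^*$, because $\ker\ell$ is a summand. Our complex is the cone of the map from the complex of the remaining forms on $\ker\ell$ to their complex on $\Pi$. By induction, the first has no homology below degree $h-1-k$ and the second has none below degree $h-k$.
\end{proof}

Let $R\subseteq\overline\Pi$ be a subspace. Call a summand $L\subseteq\Pi$ \emph{transverse} to $R$ if $\overline L\cap R=0$. Define a complex $C(\Pi,R)$ by
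\[
C_r(\Pi,R)=\bigoplus_{L_0\subsetneq\dots\subsetneq L_r}\Lambda^kL_0,
\]
where the $L_i$ are transverse to $R$ and the differential is as in (i). The inclusions $L_0\subseteq\Pi$ give a chain map $\epsilon\colon C(\Pi,R)\to\Lambda^k\Pi$, with the target in degree zero.

\begin{lemma}\label{Transverse}
If $R$ has codimension $d$ in $\overline\Pi$, then $\epsilon$ is $(d-k)$-connected. If $R=0$, then $\epsilon$ is a quasi-isomorphism.
\end{lemma}

\begin{proof}
For $R=0$, the complex $C(\Pi,R)$ is the mapping cylinder of the restriction of $\epsilon$ to flags of proper summands, and the claim follows. We proceed by induction on $\dim R$.

Choose a nonzero $x\in R$ and consider all forms $\ell\in\Pi^*$ whose reduction does not vanish on $x$. They generate $\Pi^*$, since any other form is a difference of two of them. Keep the notation $h$ and $H_I$ of Lemma \ref{Hyperplanes}. Form the double complex whose $i$-th row is
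\[
\bigoplus_{|I|=i+1}C\bigl(H_I,\,R\cap\overline{H}_I\bigr).
\]
Every summand transverse to $R$ is annihilated by at least one of our forms. So the sets $I$ for which $H_I$ contains a given flag are the faces of a nonempty simplex, and the total complex maps quasi-isomorphically to $C(\Pi,R)$.

Let $|I|=i+1$. The rank of $H_I$ is at least $h-i-1$. The space $R\cap\overline H_I$ does not contain $x$, so its dimension is at most $h-d-1$, and its codimension in $\overline H_I$ is at least $d-i$. By induction, the map from the $i$-th row to $\bigoplus_{|I|=i+1}\Lambda^kH_I$ is $(d-k-i)$-connected. Hence the total complex has a $(d-k)$-connected map to the complex with $\bigoplus_{|I|=i+1}\Lambda^kH_I$ in degree $i$. By Lemma \ref{Hyperplanes}, the map from the latter complex to $\Lambda^k\Pi$ is $(h-k-1)$-connected. It remains to note that $h-1\ge d$.
\end{proof}

We turn to Theorem \ref{Flags}. It suffices to prove it after tensoring with $A$, for every $p$. Define $K^A$ in the same way as $K$, using summands of $N_A=N\otimes A$ and $A$-valued forms. Summands of $N$ correspond bijectively to summands of $N_A$. The homology of a torsion-free abelian group is its exterior algebra, so $W^*\to W^*\otimes A$ induces an isomorphism on homology with coefficients in $A$. Therefore $K\otimes A\to K^A$ is a quasi-isomorphism.

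Put $\Pi_q=N_A\oplus A^q$ and $R_q=0\oplus\mathbb F_p^q$. Given a summand $W\subseteq N_A$ and forms $u_1,\dots,u_q\in W^*$, the graph of $(u_1,\dots,u_q)$ is a summand of $\Pi_q$ transverse to $R_q$. Every transverse summand arises in this way, because a map of lattices that is injective modulo $p$ is split injective. Thus the $q$-th row of $K^A$ is $C(\Pi_q,R_q)$.

The lattices $A^q$ form a simplicial module, the nerve of the group $A$. The maps $\epsilon$ commute with its face maps and give a chain map
\[
K^A\longrightarrow\Lambda^k\Pi_\bullet=\bigoplus_{j=0}^k\Lambda^{k-j}N_A\otimes\Lambda^j(A^\bullet).
\]
By Lemma \ref{Transverse}, it is a quasi-isomorphism on the row $q=0$ and is $(g-k)$-connected on every other row. So it is $(g-k+1)$-connected. Since $g\ge2k$, it is an isomorphism on $H_k$.

The degeneracy maps of $A^\bullet$ insert a zero coordinate. Hence the degenerate part of $\Lambda^j(A^q)$ is spanned by the monomials that omit some basis vector, and the normalized complex of $\Lambda^j(A^\bullet)$ is a single copy of $A$ in degree $j$. It follows that $H_k(\Lambda^k\Pi_\bullet)=\Lambda^k(A^k)=A$. The resulting isomorphism $H_k(K^A)\to A$ is the determinant, and Theorem \ref{Flags} follows.

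\section{Proof of Theorem \ref{Cycles}}

Assume first that $2k\le g$. Suppose that a very general principally polarized abelian variety of dimension $g$ contains a subvariety of class $m\theta_k$. By properness of the components of the relative Hilbert scheme, every principally polarized abelian variety of dimension $g$ contains a subscheme of dimension $g-k$ with this class. We have to show that $k!$ divides $m$.

We need a more flexible version of $K$. Put $U=N^*$. Let $P$ be a poset with an order-preserving map $e\mapsto N_e$ to the summands of $N$. A \emph{coefficient system} $\mathcal F$ on $P$ consists of $U$-modules $\mathcal F_e$, on which $U$ acts through its quotient $N_e^*$, and compatible equivariant maps $\mathcal F_e\to\mathcal F_{e'}$ for $e\le e'$. Let $K(P,\mathcal F)$ be the total complex of
\[
\bigoplus_{e_0<\dots<e_r}\operatorname{Bar}\bigl(N_{e_r}^*,\mathcal F_{e_0}\bigr),
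\]
where $\operatorname{Bar}$ is the bar complex computing group homology. This construction extends to bounded complexes of coefficient systems and preserves quasi-isomorphisms. For $\mathcal F_e=\Lambda^kN_e$ with the trivial action we write $K(P)$. If $N_e$ is spanned by $\mathbf e_1,\dots,\mathbf e_k$, we write $\beta_e\in K(P)$ for the cycle $\beta$ placed at $e$.

By Theorem \ref{Flags}, the cycle $\beta$ is homologous to $k!$ times another cycle. This relation involves finitely many distinct summands $N_1,\dots,N_n$, all of rank at least $k$. We number them so that $N_1$ is spanned by $\mathbf e_1,\dots,\mathbf e_k$. Let $P_0$ be the poset of subsets $J\subseteq\{1,\dots,n\}$, and let $N_J$ be the smallest summand containing $N_s$ for all $s\in J$. Sending $N_s$ to $\{s':N_{s'}\subseteq N_s\}$ transfers the relation to $K(P_0)$. Therefore
\begin{equation}\label{Divisible}
[\beta_{\{1\}}]\in k!\cdot H_k\bigl(K(P_0)\bigr).
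\end{equation}

Next we build the degeneration. Identify $U$ with $\Z^g$ by the dual basis. For each $s$ choose a positive semidefinite symmetric integer matrix $Q_s$ whose columns span $N_s\otimes\R$, and take $Q_1=\operatorname{diag}(1,\dots,1,0,\dots,0)$. Let $\Delta\subset\C^n$ be an open polydisc centered at $0$ of radius slightly larger than $1$, and let $\Delta^*$ be the complement of $\{t_1\cdots t_n=0\}$. For $t\in\Delta^*$, the period matrix
\[
\Omega(t)=i\cdot\mathrm{Id}+\sum_s\frac{6\log t_s}{2\pi i}\,Q_s
\]
has positive definite imaginary part. It defines a principally polarized abelian variety $X_t=T/U$, where $T=N\otimes\C^*$ and $u\in U$ acts by translation by $e^{-2\pi u}\prod_st_s^{6Q_su}$. The third order theta functions
\[
\vartheta_\alpha(z,t)=\sum_{v\in\alpha}e^{-\pi|v|^2/3}\,z^v\prod_st_s^{\,Q_s(v,v)},\qquad\alpha\in U/3U,
\]
embed $X_t$ in the projective space $\mathbb P$ of dimension $3^g-1$.

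\begin{lemma}\label{Spread}
After shrinking $\Delta$, keeping its radius larger than $1$, there exist a connected complex $n$-manifold $B$, a proper surjective holomorphic map $f\colon B\to\Delta$, and a holomorphic map $b\mapsto Z_b$ from $B$ to the Hilbert scheme of $\mathbb P$ with the following properties. The complement of $B^*=f^{-1}(\Delta^*)$ is a simple normal crossings divisor. For $b\in B^*$, the scheme $Z_b$ lies in $X_{f(b)}$ and has dimension $g-k$ and class $m\theta_k$.
\end{lemma}

\begin{proof}
The Hilbert point of $X_t$ is the space of linear relations among the monomials of a fixed large degree in the $\vartheta_\alpha(\cdot,t)$. These monomials are Laurent series in $z$ with coefficients holomorphic on $\Delta$, so $t\mapsto[X_t]$ is meromorphic on $\Delta$. Consider the set of pairs $(t,Z)$ with $t\in\Delta^*$ and $Z\subseteq X_t$ of dimension $g-k$. Its closure in $\Delta\times\operatorname{Hilb}(\mathbb P)$ is then analytic, with countably many irreducible components, each projective over $\Delta$.

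The condition $[Z]=m\theta_k$ is open and closed over $\Delta^*$, and the components on which it holds cover $\Delta^*$. By the theorems of Remmert and Baire, one of them maps onto $\Delta$. Cut it by general hyperplanes to obtain an irreducible subspace that is generically finite and surjective over $\Delta$, and apply Hironaka's resolution over a smaller polydisc.
\end{proof}

We regard the $t_s$ as functions on $B$. For $b\in B$ put $J(b)=\{s:t_s(b)=0\}$ and $N_b=N_{J(b)}$, and let $\sigma(b)$ be the set of components of $B\setminus B^*$ through $b$. Let $B_1\subset B$ be the compact set where all $|t_s|\le1$. Triangulate it compatibly with the components of $B\setminus B^*$ and the sets $\{|t_s|=1\}$ (\cite{Loj64}). Let $P$ be the set of open simplices, with $e\le e'$ if $e'$ is a face of $e$. The functions $J$ and $\sigma$ are constant on each $e\in P$ and preserve order, so $K(P)$ is defined.

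We have no control over the degree of $f$. The next lemma lifts \eqref{Divisible} to $B$ without multiplying by that degree.

\begin{lemma}\label{Section}
There is a chain map $K(P_0)\to K(P)$ sending $\beta_{\{1\}}$ to a combination $\sum n_e\beta_e$, taken over simplices with $J(e)=\{1\}$, in which $\sum n_e=1$.
\end{lemma}

\begin{proof}
Consider the map $\mu=(|t_1|,\dots,|t_n|)\colon B_1\to[0,1]^n$. For a face $F$ of the cube put $B_F=\mu^{-1}(F)$, and let $B_\partial$ be the preimage of the boundary of the cube. We claim that
\begin{equation}\label{Degree}
\mu_*\colon H_n(B_1,B_\partial)\longrightarrow H_n\bigl([0,1]^n,\partial[0,1]^n\bigr)=\Z
\end{equation}
is surjective.

Let $O=\{t:0<|t_s|<1\text{ for all }s\}$. Let $S\subsetneq O$ be a closed analytic subset such that $f$ is a finite covering over $O\setminus S$, and let $\mathcal L$ be the extension by zero to $O$ of the local system $f_*\Z$ on $O\setminus S$. The trace $\mathcal L\to\Z_O$ has a constructible kernel $\mathcal N$ and cokernel $\Z_S$. On a Stein manifold, a constructible sheaf has no cohomology in degrees above the complex dimension of its support (\cite[Theorem 10.3.8]{KS90}). So $H^{n+1}(O,\mathcal N)=0$ and $H^n(O,\Z_S)=0$, and the map $H^n(O,\mathcal L)\to H^n(O,\Z)$ is surjective. This map factors through the Gysin map $H^n(f^{-1}O,\Z)\to H^n(O,\Z)$. By Poincar\'e duality, the pushforward $H_n^{\mathrm{BM}}(f^{-1}O)\to H_n^{\mathrm{BM}}(O)$ on Borel--Moore homology is surjective. Since $f^{-1}O=B_1\setminus B_\partial$ and $O=(0,1)^n\times(S^1)^n$, the claim follows.

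Write $C_*$ for simplicial chains in the barycentric subdivision of $B_1$, whose simplices are the chains in $P$. For a given simplex, the faces $F$ such that $B_F$ contains it form a Boolean lattice. Therefore the sequence
\[
\dots\to\bigoplus_{\operatorname{codim}F=2}C_*(B_F)\to\bigoplus_{\operatorname{codim}F=1}C_*(B_F)\to C_*(B_1)\to C_*(B_1,B_\partial)\to0
\]
is exact. Start from a relative cycle that maps to $1$ under \eqref{Degree} and take successive boundaries. This gives chains $c_F\in C_{\dim F}(B_F)$ such that $F\mapsto c_F$ is a chain map $c$ on the cellular complex of the cube. The $0$-chains attached to the vertices all have the same degree $d$. By the acyclic carrier theorem, $\mu_*c$ is homotopic to $d$ times the standard map from cellular to singular chains, by a homotopy carried by the faces. Hence $d=1$.

To a chain $J_0\subsetneq\dots\subsetneq J_r$ in $P_0$ attach the face $F$ of the cube on which the $s$-th coordinate is $0$ for $s\in J_0$ and $1$ for $s\notin J_r$. This is an acyclic carrier, so it carries an augmentation-preserving chain map from the order complex of $P_0$ to the cellular complex of the cube. Its composite with $c$ sends $J_0\subsetneq\dots\subsetneq J_r$ to a combination of chains $e_0<\dots<e_r$ lying in $B_F$. All of them satisfy
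\[
J_0\subseteq J(e_0)\subseteq J(e_r)\subseteq J_r .
\]
We can therefore transport labels, by viewing $\xi\in\Lambda^kN_{J_0}$ in $\Lambda^kN_{e_0}$ and restricting forms from $N_{J_r}$ to $N_{e_r}$. Inclusions and restrictions are transitive, so this gives a chain map $K(P_0)\to K(P)$. It has the stated property because $d=1$.
\end{proof}

It remains to construct a homomorphism $H_k(K(P))\to\Z$ from the schemes $Z_b$. Fix $b\in B$ and write $\sigma=\sigma(b)$. Choose a small coordinate polydisc $V$ around $b$ in which the components of $B\setminus B^*$ are given by coordinates $y_j$, $j\in\sigma$. Then $t_s=\eta_s\prod_jy_j^{a_{sj}}$, where the $\eta_s$ are units. For $\rho\in\R^\sigma$ put $Q_\rho=\sum_{s,j}a_{sj}\rho_jQ_s$, and define
\[
\widehat N_b=N_b\oplus\Z^\sigma,\qquad\mathcal C_b=\bigl\{(x,\rho):\rho\in\R^\sigma_{\ge0},\ x\in Q_\rho\R^g\bigr\}.
\]
The image of a sum of positive semidefinite matrices is the sum of their images. So $\mathcal C_b$ is a convex cone which spans $\widehat N_b\otimes\R$ and contains no line. The group $U$ acts on $\widehat N_b$ and $\mathcal C_b$ by $(x,\rho)\mapsto(x+6Q_\rho u,\rho)$. This action factors through $N_b^*$ and fixes $N_b$ pointwise. For $b'\in V$ we have $\widehat N_{b'}\subseteq\widehat N_b$, and $\mathcal C_{b'}$ is a face of $\mathcal C_b$.

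A fan $\Sigma$ is \emph{admissible} at $b$ if it is a smooth projective subdivision of a rational polyhedral cone of full dimension in $\mathcal C_b$. Any finitely many rational polyhedral cones in $\mathcal C_b$ are unions of cones of one admissible fan. For $\tau\in\Sigma$, let $\Lambda_\tau\subseteq\Lambda^k\widehat N_b$ be the group of polyvectors divisible by the wedge product of the primitive generators of $\tau$. Let $\operatorname{or}(\tau)\cong\Z$ be the orientation module of $\tau$. The groups
\[
E_i(\Sigma)=\bigoplus_{\dim\tau=i}\operatorname{or}(\tau)\otimes\Lambda_\tau,\qquad0\le i\le k,
\]
form a complex under the usual boundary of cones, with $E_0=\Lambda^k\widehat N_b$. It is dual to Ishida's complex (\cite[\S3.2]{Oda88}). An element of $E_k(\Sigma)$ is an integer weight on each $k$-dimensional cone. The kernel $M(\Sigma)$ of $E_k\to E_{k-1}$ consists of the balanced weights.

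Let $Y^\circ_\Sigma$ be the smooth toric variety of $\Sigma$ with respect to $\widehat N_b$, and let $D_\tau\subseteq Y^\circ_\Sigma$ be the orbit closure of $\tau$.

\begin{lemma}\label{Toric}
The complex $E(\Sigma)$ has homology only in degree $k$. The map $\gamma\mapsto(\gamma\cdot D_\tau)_{\dim\tau=k}$ is an isomorphism from $H_{2k}(Y_\Sigma^\circ,\Z)$ to $M(\Sigma)$.
\end{lemma}

\begin{proof}
The fan is the cone over a regular triangulation of a polytope, so it has a shelling $\tau_1,\tau_2,\dots$ (\cite[\S8.2]{Zie95}). The faces of $\tau_j$ not lying in an earlier cone are those containing a certain face $\kappa_j$. Filter $E(\Sigma)$ by the shelling. The generators of $\tau_j$ form a basis of $\widehat N_b$, and its monomials split the $j$-th quotient into a direct sum over the $k$-dimensional faces $\tau$ of $\tau_j$ containing $\kappa_j$. The summand for $\tau$ has one generator for each cone between $\kappa_j$ and $\tau$. It is acyclic unless $\tau=\kappa_j$, in which case it lies in degree $k$. This proves the first assertion.

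The shelling also paves $Y_\Sigma^\circ$ by affine spaces (see \cite[\S5.2]{Ful93}). So its cohomology is free, vanishes in odd degrees, and equals its Chow ring (\cite[Example 19.1.11]{Ful98}). The Chow group of codimension $k$ is generated by the $D_\tau$, with relations given by divisors of characters on orbit closures of codimension $k-1$ (\cite{FS97}). Its dual is therefore the group of balanced weights.
\end{proof}

Let $E_b$ and $M_b$ be the direct limits of $E(\Sigma)$ and $M(\Sigma)$ under subdivision and enlargement of admissible fans. They depend only on $\sigma(b)$ and define coefficient systems on $P$. By Lemma \ref{Toric}, the inclusion of $M$, placed in degree $k$, into $E$ is a quasi-isomorphism.

Let $Y_\Sigma$ be the toric variety of $\Sigma$ with respect to the larger lattice $N\oplus\Z^\sigma$. It contains $Y^\circ_\Sigma$ and is the product of $Y^\circ_\Sigma$ with a torus. The projection to $\rho$ gives a morphism $Y_\Sigma\to\C^\sigma$, and we put
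\[
Y_\Sigma(V)=Y_\Sigma\times_{\C^\sigma}V.
\]
This is a complex manifold containing $T\times(V\cap B^*)$ as the complement of a divisor. Rescaling the $y_j$ by the torus action shows that $Y_\Sigma(V)\to Y_\Sigma$ is a homotopy equivalence.

The functions $\vartheta_\alpha$ are meromorphic on $Y_\Sigma(V)$. Indeed, along the divisor of a ray with primitive generator $(x,\rho)$, the term indexed by $v$ has order $Q_\rho(v,v)+\langle v,x\rangle$. This is bounded below, because $x$ lies in the image of $Q_\rho$. So on each toric chart all terms become holomorphic after multiplication by a single monomial. The series converges locally uniformly off the divisor, hence everywhere by the maximum principle.

Pull back the flat family $(Z_b)$ to $T\times B^*$, and let $\mathcal Z$ be its fundamental cycle of codimension $k$. It is $U$-invariant. Locally over $B$, the family is cut out by polynomials in the $\vartheta_\alpha$ with holomorphic coefficients. Therefore the closure $\overline{\mathcal Z}$ in $Y_\Sigma(V)$ is an analytic cycle. Intersection with it gives a homomorphism
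\[
w\colon M(\Sigma)=H_{2k}(Y_\Sigma^\circ)\longrightarrow H_{2k}(Y_\Sigma)=H_{2k}\bigl(Y_\Sigma(V)\bigr)\longrightarrow\Z .
\]

\begin{lemma}\label{Weights}
These maps define a $U$-invariant homomorphism $w_b\colon M_b\to\Z$, independent of the coordinates. For $b'\in V$, its restriction to $M_{b'}$ is $w_{b'}$.
\end{lemma}

\begin{proof}
Enlarging a fan gives an open embedding, which extends weights by zero and preserves intersection numbers. Subdividing a fan gives a proper birational map $\varphi$. It pushes $D_{\tau'}$ forward to $D_\tau$ if $\tau'$ lies in a cone $\tau$ of the same dimension, and to zero otherwise. By the projection formula, subdivision of weights corresponds to the Gysin pullback $\varphi^!$ on homology. Since $\varphi$ pushes the closure of $\mathcal Z$ forward to the closure of $\mathcal Z$, the same formula shows that $w$ is unchanged.

Multiplying the $y_j$ by units changes the map $Y_\Sigma(V)\to Y_\Sigma$ by the action of a map $V\to(\C^*)^\sigma$. The latter is null-homotopic, so $w_b$ does not depend on the coordinates.

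The action of $u\in U$ on $T\times(V\cap B^*)$ extends to an isomorphism $Y_\Sigma(V)\to Y_{u\Sigma}(V)$ which preserves the closure of $\mathcal Z$. It is the toric isomorphism given by $(x,\rho)\mapsto(x+6Q_\rho u,\rho)$, followed by translation by
\begin{equation}\label{Unit}
\exp\lambda_u\colon V\to T,\qquad\lambda_u=-2\pi u+6\sum_s\log\eta_s\cdot Q_su .
\end{equation}
This translation is homotopic to the identity, so $w_b$ is invariant.

Finally, given an element of $M_{b'}$, choose $\Sigma$ admissible at $b$ so that its restriction $\Sigma'$ to $\mathcal C_{b'}$ is admissible at $b'$ and carries this element. For a small polydisc $V'$ around $b'$, the part of $Y_\Sigma(V)$ over $V'$ is $Y_{\Sigma'}(V')$. Up to homotopy, its inclusion is the toric inclusion $Y_{\Sigma'}\to Y_\Sigma$. The subvariety $Y^\circ_{\Sigma'}\subseteq Y^\circ_\Sigma$ misses $D_\tau$ for $\tau\notin\Sigma'$. For $\tau\in\Sigma'$ it meets $D_\tau$ transversally, in its own orbit closure of $\tau$. So this inclusion extends weights by zero, and $w_b$ restricts to $w_{b'}$.
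\end{proof}

By Lemma \ref{Weights}, the map $w_b$ is constant on each simplex of $P$, and these maps together vanish on the boundaries in degree zero of $K(P,M)$. Using the inclusions $\Lambda^kN_b\subseteq\Lambda^k\widehat N_b=E_0$, we obtain a homomorphism
\[
\Phi\colon H_k\bigl(K(P)\bigr)\longrightarrow H_k\bigl(K(P,E)\bigr)\cong H_0\bigl(K(P,M)\bigr)\xrightarrow{\ w\ }\Z .
\]

\begin{lemma}\label{Value}
If $J(e)=\{1\}$, then $\Phi(\beta_e)=\pm m$, with a sign depending only on $k$.
\end{lemma}

\begin{proof}
All signs below depend only on $k$. Take $b\in e$ and put $G=N_1^*=\Z^k$. Then $\Phi(\beta_e)$ is the image of $\beta$ under
\[
H_k(G,\Lambda^kN_1)\to H_k(G,E_b)\cong H_0(G,M_b)\to\Z.
\]
This makes sense at every $b\in B$ with $J(b)=\{1\}$. Every component of $B\setminus B^*$ through $b$ lies in $\{t_1=0\}$. By Lemma \ref{Weights} we may therefore move $b$ slightly and assume that it lies on a single component $\{y=0\}$. Then $\mathcal C_b$ is the cone over $\R^k\times\{1\}$, and $u\in G$ acts on this slice by translation by $au$, for some integer $a>0$.

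Let $\Sigma$ be the cone over the unimodular triangulation of $\R^k$ by the hyperplanes $x_i\in\Z$ and $x_i-x_j\in\Z$. It is $G$-invariant and is an increasing union of admissible fans, so we may compute in $E(\Sigma)$. The wedge product identifies $\Lambda^k\widehat N_b$ with the group $\mathrm{Aff}$ of integral affine functions on the slice. The polyvector $\mathbf e_1\wedge\dots\wedge\mathbf e_k$ becomes the constant $1$, and $\Lambda_\tau$ becomes the group of functions vanishing on $\tau$. Let $\widetilde C$ be the augmented chain complex of the triangulation, graded by the dimension of cones. Tensoring with the function $1$ gives a map of exact sequences
\[
\begin{array}{ccccccccc}
0&\to&\Z&\to&\widetilde C&\to&C&\to&0\\
&&\downarrow&&\downarrow&&\downarrow\\
0&\to&E(\Sigma)&\to&\widetilde C\otimes\mathrm{Aff}&\to&C'&\to&0 .
\end{array}
\]
Here $C'$ consists of chains in which the coefficient of a simplex is an integral affine function on that simplex.

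The middle complexes are acyclic. So $H_k(G,\Z)\to H_k(G,E(\Sigma))$ is identified with $H_{k+1}(G,C)\to H_{k+1}(G,C')$. Both $C$ and $C'$ consist of free $G$-modules, so these last groups can be computed on the torus $\R^k/a\Z^k$. The first is generated by the fundamental class. The second is the group of continuous functions on the torus that are integral affine on each simplex, and the fundamental class maps to the constant $1$.

Likewise, $H_{k+1}(C')$ is the group of such functions on $\R^k$ with compact support. The isomorphism $H_0(G,H_{k+1}(C'))\cong H_{k+1}(G,C')$ sums a function over its translates. Hence the constant $1$ comes from $\sum_v\delta_v$, where $v$ runs over $\{0,\dots,a-1\}^k$ and $\delta_v$ equals $1$ at $v$ and $0$ at all other vertices. The connecting isomorphism $H_{k+1}(C')\to M(\Sigma)$ records the change of slope across each wall. For $\delta_v$ these changes are, up to a common sign, the intersection numbers of the compact toric divisor $D_v\subset Y_\Sigma^\circ$ with the toric curves. We conclude that
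\[
\Phi(\beta_e)=\pm\sum_v\overline{\mathcal Z}\cdot D_v .
\]

To compute this sum, put $Y=Y_\Sigma(V)$ and view $G$ as the subgroup $\Z^k\times0$ of $U$. There are two actions of $G$ on $Y$: the given one, and the toric one obtained by omitting the factor \eqref{Unit}. Extend $\lambda_u$ linearly to $u\in\R^k$, and let $G$ act on $\R^k$ by integer translations. The diffeomorphism
\[
\Psi(\zeta,x)=(\exp\lambda_x\cdot\zeta,\,x)
\]
of $Y\times\R^k$ carries the diagonal toric action to the diagonal given action. We may assume that $|y|<1$ on $V$. The toric action on $Y$ is then free and properly discontinuous, and the quotient $Y/G$ is the product of a torus, a polydisc and Mumford's proper family over the disc (\cite{Mum72}). This family has general fiber $(\C^*/y^{a\Z})^k$, which is homologous to its special fiber $\sum_vD_v$.

The invariant cycle $\Psi^{-1}(\overline{\mathcal Z}\times\R^k)$ defines a class in $H^{2k}((Y\times\R^k)/G)=H^{2k}(Y/G)$ whose pullback to $Y$ is $[\overline{\mathcal Z}]$. So $\sum_v\overline{\mathcal Z}\cdot D_v$ is the value of this class on $(\C^*/y^{a\Z})^k$. Under $\Psi$, this torus maps to $X_t$, and its first homology maps isomorphically onto the lattice spanned by $\mathbf e_i$ and $\Omega(t)\mathbf e_i$ for $i\le k$. The polarization is unimodular on this lattice, so $m\theta_k$ takes the value $\pm m$ on the torus.
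\end{proof}

Apply the chain map of Lemma \ref{Section} to \eqref{Divisible}, and then apply $\Phi$. By Lemma \ref{Value},
\[
\pm m=\sum_en_e\Phi(\beta_e)\in k!\,\Z .
\]
Since $k!\,\theta_k=[\Theta]^k$ is algebraic, we get $m_k(g)=k!$ for $2k\le g$.

Now let $2k>g$ and put $d=g-k$; we may assume that $d\ge1$. Specialize a cycle of class $m_k(g)\theta_k$ to a product $X'\times X''$, where $X'$ is very general of dimension $2d$, and push it forward to $X'$. The result has class $m_k(g)\theta_d$. Hence $m_d(2d)=d!$ divides $m_k(g)$, and Theorem \ref{Cycles} is proved.

\end{document}
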